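\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\IZ{{\mathbb Z}}
\def\IR{{\mathbb R}}
\def\IP{{\mathbb P}}
\def\IE{{\mathbb E}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\oK{\overline K}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Disconnection of a cylinder with an arbitrary base]{The Disconnection Time of a Discrete Cylinder with an Arbitrary Base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J10, 60K35, 60G15}
\keywords{disconnection time, random walk, discrete cylinders, Gaussian free field}

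\begin{abstract}
Let $G$ be a finite connected graph and $T_G$ the time at which simple random walk disconnects $G\times\IZ$. We prove that $P[T_G\le t]\le C\exp\{-c|G|^2/t\}$ for all $t\ge1$, with constants depending only on the maximal degree. Hence the laws of $|G|^2/T_G$ are tight over all bases of bounded degree, and Benjamini's conjecture $T_G=|G|^{2+o(1)}$ holds. When $G$ is a torus of dimension $d\ge2$, we give a lower bound of the same form at every time when the probability is not zero. The proof also shows that the critical levels $h_*$ of the Gaussian free field and $u_*$ of random interlacements are positive on every transient graph of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

Random walk on an infinite cylinder with a finite base is recurrent, so its trajectory eventually cuts the cylinder in two. This note asks how soon that can happen. We obtain a bound which holds at all times and involves the base only through its size and its maximal degree.

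The setting is the following. Let $G$ be a finite connected graph with degrees at most $\Delta$, and give
\begin{equation}
E=G\times\IZ
\end{equation}
the product graph structure. A finite set $S\subseteq E$ \emph{disconnects} $E$ if, for large $M$, no path in $E\setminus S$ joins $G\times[M,\infty)$ to $G\times(-\infty,-M]$. Let $P_x$ govern the simple random walk $(X_n)_{n\ge0}$ on $E$ started at $x$, and set
\begin{equation}
T_G=\inf\{n\ge0;\ X_{[0,n]}\text{ disconnects }E\}.
\end{equation}
We write $T_N$ when $G=(\IZ/N\IZ)^d$. The walk has to visit every vertical line, so $T_G\ge|G|-1$.

For tori, Dembo and Sznitman proved in \cite{DS06} that $T_N=N^{2d+o(1)}$, and in \cite{DS08} that the laws of $N^{2d}/T_N$ are tight when $d\ge17$. Sznitman \cite{Sz09b,Sz09a} extended this to $d\ge2$ and proved the tightness of $T_N/N^{2d}$. Li, Liu and Wang \cite{LLW}, using the sharpness theorem of \cite{DGRST}, then showed for $d\ge2$ that $T_N/N^{2d}$ converges in law. The limit is the first time at which the maximal local time of a Brownian motion reaches $u_*/\sqrt{d+1}$, where $u_*$ is the critical level of random interlacements on $\IZ^{d+1}$.

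Less is known for other bases. Benjamini conjectured that $T_G=|G|^{2+o(1)}$ for all large connected graphs of uniformly bounded degree, see the introduction of \cite{Sz08}. Sznitman \cite[Theorem 1.2 and (1.16)]{Sz08} proved the upper half: for fixed $\Delta$ and $\varepsilon>0$,
\begin{equation}\label{upper}
\lim_{|G|\to\infty}\ \inf_{x\in E}P_x\big[T_G\le|G|^2(\log|G|)^{4+\varepsilon}\big]=1 .
\end{equation}
He obtained the lower bound $|G|^{2-o(1)}$ under additional assumptions, either on the spectral gap of $G$ or on the behavior of the walk in a large enough piece of $G$. Our main result needs no such assumption, and has no loss in the exponent.

\begin{theorem}\label{main}
There are $c,C>0$, depending only on $\Delta$, such that for every finite connected graph $G$ with degrees at most $\Delta$, every $x\in E$ and every $t\ge1$,
\begin{equation}\label{mainbound}
P_x[T_G\le t]\le C\exp\Big\{-c\,\frac{|G|^2}{t}\Big\}.
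\end{equation}
One can take $C=12/\lambda$ and $c=2^{-11}\lambda^4$, with $\lambda=1/(160(\Delta+2))$.
\end{theorem}

Thus the laws of $|G|^2/T_G$, $|G|\ge2$, are tight, and even have a uniformly bounded exponential moment. Together with \eqref{upper}, this proves Benjamini's conjecture.

The theorem also adds to what is known on tori. When $t=o(N^{2d})$, the limit law of \cite{LLW} only says that $P_x[T_N\le t]$ tends to $0$. The next result shows that \eqref{mainbound} gives the correct exponential order over the whole range of times.

\begin{theorem}\label{torus}
For $d\ge2$ there are $c,C>0$ such that for all $N\ge3$ and $t\ge N^d-1$,
\begin{equation}\label{twosided}
c\exp\{-CN^{2d}/t\}\le P_0[T_N\le t]\le C\exp\{-cN^{2d}/t\}.
\end{equation}
\end{theorem}

Our method has a consequence for infinite graphs. Let $\Gamma$ be a connected transient graph with unit conductances. Let $\varphi$ be its Gaussian free field, whose covariance is the Green function of the combinatorial Laplacian. Let $\cV^u$ be the vacant set of random interlacements, characterized by $P[S\subseteq\cV^u]=e^{-u\capa(S)}$ for finite $S$, where $\capa(S)$ is the effective conductance from $S$ to infinity. Write $h_*$ and $u_*$ for the suprema of the levels at which $\{\varphi>h\}$ and $\cV^u$ have an infinite cluster with positive probability.

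\begin{corollary}\label{infinite}
Assume that $\Gamma$ has degrees at most $D$, and let $0\le h<\lambda=1/(10D)$. For finite $A\subset\Gamma$, the probability that no infinite cluster of $\{\varphi>h\}$ meets $A$ is at most $\exp\{-\frac12(\lambda-h)^2\capa(A)\}$. The same holds for $\cV^{h^2/2}$. In particular $h_*\ge\lambda$ and $u_*\ge\lambda^2/2$.
\end{corollary}

The bound $h_*\ge0$ goes back to Bricmont, Lebowitz and Maes \cite{BLM} and holds on all transient graphs \cite{AS}. Strict positivity of $h_*$ or $u_*$ was known in particular settings, including $\IZ^d$ \cite{DPR18,SiSz}, classes of trees \cite{AS}, graphs with regular volume growth and Green function decay \cite{DPR25}, and, for $u_*$, supercritical percolation clusters \cite{CLN}.

\medskip
The proof of Theorem \ref{main} has three steps. We first consider the free field on a finite network and explore the negative cluster of a set $A$. The field is non-negative on the outer boundary of this cluster, which is the fact used in \cite{BLM}. We show that on average it is at least $\lambda$ there, where $\lambda>0$ depends only on the degree bound (Proposition \ref{gap}). Height gaps of this kind are known in the plane \cite{SS}, and were combined there with exploration martingales by Ding, Wirth and Wu \cite{DWW}. Lemma \ref{connection} is what allows us to do without any geometry. We then differentiate in the level, as is done for metric graphs in \cite{DPR23}. This shows that the non-negative sites are exponentially unlikely to cut $A$ off, even when the mean of the field is slightly positive (Theorem \ref{field}).

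The second step compares the range of a killed walk with the set of non-negative sites (Proposition \ref{compare}). The inequality is a one-sided relative of Eisenbaum's isomorphism theorem \cite{Ei} and of Lupu's coupling \cite{Lu}, and we prove it directly.

In the last step we fold the cylinder, by repeated reflections, onto a slab whose height is a large multiple of $t/|G|$. A single vacant crossing of the slab unfolds into an infinite vertical path in $E$. So no crossings have to be glued together, and no uniqueness of large vacant components is needed.

Section 2 contains the first two steps. Section 3 contains the folding argument and the proofs of the three results above. Except for the explicit values in Theorem \ref{main}, the letters $c,C$ denote positive constants which may change from line to line. In the proof of Theorem \ref{torus} they depend only on $d$.

\section{Preparation}

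In this section we fix a finite network and prove Theorem \ref{field} and Proposition \ref{compare}. We begin with some notation.

Let $\Lambda$ be a finite set and $\dagger$ an extra point. Let $w_{xy}=w_{yx}\ge0$ be weights on $\Lambda\cup\{\dagger\}$, with $w_{xx}=0$. For $x,y\in\Lambda$ we write $x\sim y$ if $w_{xy}>0$; the words path and neighbor refer to this graph on $\Lambda$. For $x\in\Lambda$ put $\kappa_x=w_{x\dagger}$ and $\mu_x=\kappa_x+\sum_{y\in\Lambda}w_{xy}$, and let $B=\{x;\ \kappa_x>0\}$. We assume that $\Lambda$ is connected, that $B\ne\emptyset$, and that for some $D\ge1$,
\begin{equation}\label{hyp}
w_{xy}\ge1\ \text{ when }x\sim y,\qquad \mu_x\le D\ \text{ for all }x\in\Lambda .
\end{equation}
We set $\lambda=1/(10D)$.

Let $Q_x$ govern the chain $(Y_n)$ started at $x$, with transition probabilities $p(x,y)=w_{xy}/\mu_x$, and stopped at $\dagger$. Write $E^Q_x$ for the expectation, $\cR$ for the set of points of $\Lambda$ visited, and $H_U$ for the entrance time in $U$. For $U\subseteq\Lambda$ let
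\begin{equation}\label{equil}
e_U(y)=\sum_{x\in\Lambda}\kappa_x\,Q_x[H_U<\infty,\,Y_{H_U}=y],\qquad \capa(U)=\sum_{y\in U}e_U(y).
\end{equation}
Then $\capa(U)$ is the effective conductance between $U$ and $\dagger$. It increases with $U$, and is the minimum, over $v:\Lambda\to\IR$ equal to $1$ on $U$, of
\[
\cE(v)=\sum_{\{x,y\}\subseteq\Lambda}w_{xy}(v_x-v_y)^2+\sum_{x\in\Lambda}\kappa_xv_x^2 .
\]

Under $\IP_s$, the field $\psi\in\IR^\Lambda$ has density proportional to $\exp\{-\frac12\cE(\psi-s)\}$, and we put $\psi_\dagger=s$. \emph{We always take $s\ge0$.} Differentiating the density gives, for any event $\cA$,
\begin{equation}\label{deriv}
\frac{d}{ds}\IP_s[\cA]=\IE_s\Big[\sum_{x\in\Lambda}\kappa_x(\psi_x-s);\ \cA\Big].
\end{equation}
We recall the Markov property. Given its values on $U$, the field is Gaussian. The conditional mean of $\psi_x$ is the $Q_x$-average of $\psi$ at the entrance point in $U\cup\{\dagger\}$. The conditional variance is the effective resistance between $x$ and $U\cup\{\dagger\}$. By \eqref{hyp} this variance is at most $1$ if $x$ has a neighbor in $U$. It equals $1/\mu_x$ if $U=\Lambda\setminus\{x\}$.

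For $A\subseteq\Lambda$, let $K_A$ be the set of points joined to $A$ by a path on which $\psi<0$, endpoints included. Let $\oK_A$ consist of $A$, $K_A$ and the neighbors of $K_A$. Then $\psi\ge0$ on $\oK_A\setminus K_A$. The event that $K_A$ equals a given set depends only on the field on the corresponding set $\oK_A$. So the Markov property holds with $U=\oK_A$, given the $\sigma$-field $\cG_A$ generated by $K_A$ and the values on $\oK_A$. A walk started outside $\oK_A$ can only enter it through $\oK_A\setminus K_A$, and therefore
\begin{equation}\label{posmean}
\IE_s[\psi_x\mid\cG_A]\ge0\quad\text{on }\{x\notin K_A\}.
\end{equation}

Our first lemma says that conditioning $x$ to be in $K_A$ cannot make $\psi_x$ very negative, if a neighbor of $x$ is kept out of $K_A$. We write $a^\pm=\max(\pm a,0)$.

\begin{lemma}\label{connection}
Let $A,F\subseteq\Lambda$, $y\in F$ and $x\sim y$. Then
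\begin{equation}\label{conn}
\IE_s[\psi_x^-;\ K_A\cap F=\emptyset,\ x\in K_A]\le4\,\IP_s[K_A\cap F=\emptyset,\ x\in K_A].
\end{equation}
\end{lemma}

\begin{proof}
The event $\{K_A\cap F=\emptyset\}$ equals $\{K_F\cap A=\emptyset\}$, so it belongs to $\cG_F$. We condition on $\cG_F$, assume that this event occurs, and write $\IP,\IE$ for the conditional law and expectation. The negative points of $\oK_F$ lie in $K_F$, so $K_A$ does not meet $\oK_F$. We may therefore assume that $x\notin\oK_F$.

The field is now known on $\oK_F$, and we reveal further values one at a time. At each step we take the first unrevealed point, in some fixed order, which belongs to $A$ or is a neighbor of a negative point found at an earlier step. The procedure ends after $\nu\le|\Lambda|$ steps, when the revealed set is $\oK_F\cup\oK_A$. Let $\cF_n$ be the information available after $n\wedge\nu$ steps, and
\[
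M_n=\IE[-\psi_x\mid\cF_n].
\]
Since $y$ is revealed from the start, $\mathrm{Var}(\psi_x\mid\cF_n)\le1$ for all $n$. Given $\cF_n$, the increment $M_{n+1}-M_n$ is a centered Gaussian variable with variance at most $1$. By \eqref{posmean}, $M_0\le0$.

If $x\in K_A$, then $M_\nu=\psi_x^->0$. If $x\notin K_A$, a walk from $x$ can enter $\oK_F\cup\oK_A$ only at a point outside $K_F\cup K_A$. The field is non-negative at such a point, so $M_\nu\le0$. Hence it suffices to prove
\begin{equation}\label{mart}
\IE[M_\nu^+]\le4\,\IP[M_\nu>0].
\end{equation}

Let $\sigma=\inf\{n;\ M_n\ge1\}$ and $\Sigma=\{\sigma\le\nu\}$. On $\Sigma$, given $\cF_\sigma$, the variable $M_\nu-M_\sigma$ is centered with variance at most $1$. Its positive part thus has mean at most $\frac12$. By Cantelli's inequality it exceeds $-1$ with probability at least $\frac12$. This gives
\[
\IE[(M_\nu-M_\sigma)^+;\Sigma]\le\tfrac12\IP[\Sigma],\qquad \IP[\Sigma]\le2\,\IP[M_\nu>0].
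\]
A Gaussian variable with mean below $1$ and variance at most $1$, conditioned to be at least $1$, exceeds $1$ on average by at most $\sqrt{2/\pi}<1$. Applying this at each step, we get $\IE[M_\sigma-1;\Sigma]\le\IP[\Sigma]$. Finally
\[
M_\nu^+\le1\{M_\nu>0\}+1_\Sigma\big((M_\sigma-1)+(M_\nu-M_\sigma)^+\big),
\]
so that $\IE[M_\nu^+]\le\IP[M_\nu>0]+\frac32\IP[\Sigma]$. The claim \eqref{mart} follows.
\end{proof}

We can now prove the height gap.

\begin{proposition}\label{gap}
Let $A,F\subseteq\Lambda$, $y\in F$, and $\cA=\{K_A\cap F=\emptyset,\ y\in\oK_A\}$. Then
\begin{equation}
\IE_s[\psi_y;\cA]\ge\lambda\,\IP_s[\cA].
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\IP_s[\cA]>0$. Let $x\sim y$. On $\cA\cap\{x\notin K_A\}$, given $\cG_A$, the variable $\psi_x$ has non-negative mean by \eqref{posmean}, and variance at most $1$ because $y\in\oK_A$. So $\IE_s[\psi_x^-\mid\cG_A]\le1$ on this event. The event $\cA\cap\{x\in K_A\}$ is the one in \eqref{conn}. Hence $\IE_s[\psi_x^-\mid\cA]\le4$. As $\psi_\dagger\ge0$, we conclude that
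\begin{equation}\label{mbound}
\IE_s[m^-\mid\cA]\le4,\quad\text{where }m=\sum_{x\in\Lambda\cup\{\dagger\}}p(y,x)\psi_x .
\end{equation}

On $\cA$ we have $\psi_y\ge0$, and replacing $\psi_y$ by another non-negative value does not change $K_A$. So, given $\cA$ and all the other coordinates, $\psi_y$ is a Gaussian variable with mean $m$ and variance $1/\mu_y$, conditioned to be non-negative. The Mills ratio bound $\int_a^\infty e^{-z^2/2}dz\ge e^{-a^2/2}/(1+a)$, $a\ge0$, shows that its density is at most
\[
\sqrt{\mu_y}\,(1+\sqrt{\mu_y}\,m^-)\le D(1+m^-).
\]
A non-negative variable with density at most $b$ has mean at least $1/(2b)$. By Jensen's inequality and \eqref{mbound},
\[
\IE_s[\psi_y\mid\cA]\ge\IE_s\Big[\frac1{2D(1+m^-)}\ \Big|\ \cA\Big]\ge\frac1{10D}.\qedhere
\]
\end{proof}

From now on we fix $A\subseteq\Lambda$. We say that $U\subseteq\Lambda$ \emph{separates} if every path from $A$ to $B$ meets $U$, and define
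\begin{equation}
\cD(U)=\big\{U\cup\{\psi\ge0\}\text{ separates}\big\},\qquad \cD=\cD(\emptyset)=\{K_A\cap B=\emptyset\}.
\end{equation}

\begin{theorem}\label{field}
For $0\le s\le\lambda$,
\begin{equation}
\IP_s[\cD]\le\exp\big\{-\tfrac12(\lambda-s)^2\capa(A)\big\}.
\end{equation}
\end{theorem}

\begin{proof}
Since $\cD\in\cG_A$, we can condition on $\cG_A$ in \eqref{deriv}. The Markov property and \eqref{equil} give
\begin{equation}\label{deriv2}
\frac d{ds}\IP_s[\cD]=\sum_{y\in\Lambda}\IE_s\big[e_{\oK_A}(y)\,(\psi_y-s);\ \cD\big].
\end{equation}
We expand the equilibrium measure over paths:
\[
e_{\oK_A}(y)=\sum_\gamma\kappa_{\gamma_0}\prod_{i<n}p(\gamma_i,\gamma_{i+1})\ 1\{\gamma_0,\dots,\gamma_{n-1}\notin\oK_A,\ y\in\oK_A\}.
\]
Here $\gamma=(\gamma_0,\dots,\gamma_n)$, $n\ge0$, runs over the paths with $\gamma_0\in B$, $\gamma_n=y$ and $\gamma_0,\dots,\gamma_{n-1}\notin A$. Let $F_\gamma$ consist of $B$, the points $\gamma_0,\dots,\gamma_{n-1}$ and their neighbors. Then $y\in F_\gamma$, also when $n=0$, and
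\[
\cD\cap\{\gamma_0,\dots,\gamma_{n-1}\notin\oK_A,\ y\in\oK_A\}=\{K_A\cap F_\gamma=\emptyset,\ y\in\oK_A\}.
\]
We apply Proposition \ref{gap} for each $\gamma$ and add up the resulting non-negative terms. This yields $\IE_s[e_{\oK_A}(y)\psi_y;\cD]\ge\lambda\,\IE_s[e_{\oK_A}(y);\cD]$. Inserting this in \eqref{deriv2}, we find for $s\le\lambda$ that
\[
\frac d{ds}\IP_s[\cD]\ge(\lambda-s)\,\IE_s[\capa(\oK_A);\cD]\ge(\lambda-s)\capa(A)\,\IP_s[\cD].
\]
It remains to integrate from $s$ to $\lambda$ and use $\IP_\lambda[\cD]\le1$.
\end{proof}

The last result of this section passes from the field to the walk.

\begin{proposition}\label{compare}
Let $\Phi_s(U)=\IP_s[\cD(U)]$. For $x\in\Lambda$ and $U\subseteq\Lambda$,
\begin{equation}\label{comp}
s\,E^Q_x[\Phi_s(U\cup\cR)]\le\IE_s[\psi_x;\cD(U)].
\end{equation}
In particular,
\begin{equation}\label{comp2}
s\,Q_x[\cR\text{ separates}]\le\IE_s[\psi_x;\cD].
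\end{equation}
\end{proposition}

\begin{proof}
Put $a(x,U)=\IE_s[\psi_x;\cD(U)]$ for $x\in\Lambda\cup\{\dagger\}$, and let $x\in\Lambda$. The event $\cD(U\cup\{x\})$ contains $\cD(U)$, and the two coincide on $\{\psi_x\ge0\}$. Moreover $\cD(U\cup\{x\})$ does not depend on $\psi_x$. Therefore
\[
a(x,U)\ge a(x,U\cup\{x\})=\sum_{y\in\Lambda\cup\{\dagger\}}p(x,y)\,a(y,U\cup\{x\}).
\]
So $a(Y_n,U\cup\{Y_0,\dots,Y_{n-1}\})$, stopped at the a.s.\ finite time $H_\dagger$, is a bounded supermartingale under $Q_x$. Its final value is $a(\dagger,U\cup\cR)=s\,\Phi_s(U\cup\cR)$, which proves \eqref{comp}. For \eqref{comp2}, take $U=\emptyset$ and note that $\Phi_s(\cR)=1$ when $\cR$ separates.
\end{proof}

\section{Denouement}

We now apply Section 2 to a folded copy of the cylinder.

\begin{proof}[Proof of Theorem \ref{main}]
Let $D=16(\Delta+2)$, so that $\lambda=1/(10D)$ is as in the statement. We may assume that $t$ is an integer and $|G|\ge2$. Since $T_G\ge|G|-1$, we may also assume that $t\ge|G|/2$. Let $L$ be an integer with $1\le L\le|G|$, to be chosen later, and set
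\[
\Lambda=G\times\{0,\dots,L\},\qquad A=G\times\{0\},\qquad B=G\times\{L\}.
\]

Define $\pi:E\to\Lambda$ by $\pi(g,z)=(g,\mathrm{dist}(z,2L\IZ))$. It maps each slab $G\times[jL,(j+1)L]$ isomorphically onto $\Lambda$. Suppose that a path from $A$ to $B$ avoids $\pi(X_{[0,t]})$. Its preimages in two consecutive slabs share an endpoint. So its full preimage is a connected set which reaches every height and avoids $X_{[0,t]}$, and $T_G>t$. Also, the law of $T_G$ does not depend on the height of the starting point. If $g$ is the $G$-component of $x$, it follows that
\begin{equation}\label{fold}
P_x[T_G\le t]\le\frac1{L+1}\sum_{z=0}^LP_{(g,z)}\big[\pi(X_{[0,t]})\text{ separates}\big].
\end{equation}

The process $\pi(X_n)$ is the random walk on $\Lambda$ with weights $b_{yy'}=1$ on the edges inside $A$ or inside $B$, and $b_{yy'}=2$ on all other edges. Write $b_y=\sum_{y'}b_{yy'}$. We compare it with a walk killed through $B$. Put
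\[
f(g',z)=1+\frac{z^2}{L^2}\in[1,2],\qquad w_{yy'}=b_{yy'}f(y)f(y'),\qquad\kappa_y=\frac4L\,1\{y\in B\}.
\]
The sum $\sum_{y'}b_{yy'}(f(y')-f(y))$ equals $2L^{-2}$ on $A$, where $b_y\ge2$. It equals $4L^{-2}$ strictly between $A$ and $B$, where $b_y\ge4$. It is at most $-2/L$ on $B$, where $f=2$. In all three cases
\[
\mu_y\le(1+L^{-2})\,b_yf(y)^2\le D .
\]
Thus \eqref{hyp} holds, and for $y,y'\in\Lambda$,
\[
p(y,y')\ge e^{-1/L^2}\,\frac{f(y')}{f(y)}\,\frac{b_{yy'}}{b_y}.
\]
The probability that $Y$ follows a given path of $t$ steps is therefore at least $\frac12e^{-t/L^2}$ times the probability that $\pi(X)$ does. For $v:\Lambda\to\IR$ write $\overline v(g')=\frac1{L+1}\sum_{z=0}^Lv(g',z)$. From \eqref{fold} and \eqref{comp2} we obtain, for $s>0$,
\begin{equation}\label{tofield}
P_x[T_G\le t]\le\frac2s\,e^{t/L^2}\,\IE_s\big[\overline\psi(g);\cD\big].
\end{equation}

We need to bound $\capa(A)$ and the variance of $\overline\psi(g)$. The $L$ vertical edges of a column, together with the edge from its top to $\dagger$, have total resistance at most $L/2+L/4\le L$. The Cauchy--Schwarz inequality, applied in each column, gives
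\begin{equation}\label{column}
\sum_{g'\in G}\max_zv(g',z)^2\le L\,\cE(v)\quad\text{for all }v:\Lambda\to\IR .
\end{equation}
Taking $v=1$ on $A$, we see that
\begin{equation}\label{capA}
\capa(A)\ge|G|/L .
\end{equation}
Since $L\le|G|$, some connected subset of $G$ with $L$ points contains $g$. By \eqref{column}, one of its points $g'$ satisfies $\overline v(g')^2\le\cE(v)$. Joining $g$ to $g'$ by a path of fewer than $L$ edges, we get
\[
\big(\overline v(g)-\overline v(g')\big)^2\le L\sum_{\{g_1,g_2\}\text{ edge of }G}\big(\overline v(g_1)-\overline v(g_2)\big)^2\le\frac L{L+1}\,\cE(v).
\]
Hence $\overline v(g)^2\le4\cE(v)$ for all $v$. The variance of $\overline\psi(g)$ is $\sup_{v\neq0}\overline v(g)^2/\cE(v)$, so it is at most $4$.

Take $s=\lambda/2$, so that $\IE_s[\overline\psi(g)^2]\le9$. We apply the Cauchy--Schwarz inequality in \eqref{tofield}, and then Theorem \ref{field} and \eqref{capA}:
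\begin{equation}\label{almost}
P_x[T_G\le t]\le\frac{12}\lambda\exp\Big\{\frac t{L^2}-\frac{\lambda^2|G|}{16L}\Big\}.
\end{equation}
Now let $L=\lceil32t/(\lambda^2|G|)\rceil$. As $t\ge|G|/2$, we have $L\le64t/(\lambda^2|G|)$. If $L\le|G|$, the exponent in \eqref{almost} is at most
\[
-\frac{\lambda^2|G|}{32L}\le-2^{-11}\lambda^4\,\frac{|G|^2}t ,
\]
which proves \eqref{mainbound}. If $L>|G|$, then $|G|^2/t<64/\lambda^2$, and the right-hand side of \eqref{mainbound} exceeds $1$.
\end{proof}

For the lower bound on tori we use a variant of the dyadic embeddings of R\'ath \cite{Ra}, which go back to the renormalization scheme of \cite{SiSz}.

\begin{proof}[Proof of Theorem \ref{torus}]
The upper bound is Theorem \ref{main}. The walk can sweep level $0$ in $N^d-1$ steps, so $P_0[T_N\le N^d-1]\ge(2d+2)^{-N^d}$. This gives the lower bound when $N$ or $t/N^d$ is bounded by a constant. For the remaining cases it suffices to show that for large $N$,
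\begin{equation}\label{goal}
P_0[T_N\le CN^dR]\ge\tfrac12\,e^{-CN^d/R}
\end{equation}
whenever $R$ is a power of $4$ in $[C,N]$, or $R\ge CN$. Indeed consecutive admissible values of $R$ have bounded ratios, so one can choose $R$ of order $t/N^d$.

We view $X$ as the projection of a simple random walk on $\IZ^{d+1}$, and write $|\cdot|$ for the sup-norm. For $x\in\IZ^{d+1}$ define families of sets by $\cT_0(x)=\{\{x\}\}$ and
\[
\cT_{n+1}(x)=\big\{S\cup S';\ S\in\cT_n(x),\ S'\in\cT_n(x'),\ |x'-x|=4^n\big\}.
\]
By induction, every unbounded connected set containing $x$ contains a member of $\cT_n(x)$. Let $W=\{0,\dots,N-1\}^d\times\{0\}$. If $E$ is not disconnected, an unbounded vacant component meets level $0$, and it can be lifted through a point of $W$. So for any $n$,
\begin{equation}\label{criterion}
\parbox{0.8\textwidth}{$E$ is disconnected once the walk has hit the projection of every $S\in\cT_n(x)$, for every $x\in W$.}
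\end{equation}

Again by induction, the members of $\cT_n(x)$ lie within distance $(4^n-1)/3$ of $x$. Hence the sets $S,S'$ in the definition of $\cT_{n+1}(x)$ are at distance at least $4^n/3$ from each other. It follows that each $S\in\cT_n(x)$ has $2^n$ points and, since $d\ge2$,
\begin{equation}\label{spread}
\sum_{y'\in S}(1+|y-y'|)^{1-d}\le1+3\sum_{j\ge0}2^j4^{-j}=7\quad\text{for }y\in S .
\end{equation}
The recursion $|\cT_{n+1}(x)|\le(3\cdot4^n)^{d+1}|\cT_n(x)|^2$ gives $|\cT_n(x)|\le e^{C2^n}$.

Let $r=4^n$ be large and $S\in\cT_n(x)$. By the local limit theorem, a walk on $\IZ^{d+1}$ started within distance $3r$ of $x$ makes on average at least $c2^nr^{1-d}$ visits to $S$ by time $r^2$. By \eqref{spread} and the decay of the Green function, a walk started in $S$ makes on average at most $C$ visits to $S$ in total. Thus
\begin{equation}\label{hit}
\text{from }z\text{ with }|z-x|\le3r,\text{ the walk hits }S\text{ by time }r^2\text{ with probability}\ge c2^nr^{1-d}.
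\end{equation}
We put $k=\lceil\beta r^{d-1}\rceil$, where $\beta$ is a large constant depending only on $d$.

\smallskip
\emph{Case 1: $R=r\in[C,N]$.} List the points of $W\cap r\IZ^{d+1}$ as $x_1=0,x_2,\dots,x_J$, with $|x_{i+1}-x_i|=r$. Then $J\le C(N/r)^d$, and the balls $V_i$ of radius $r$ around the $x_i$ cover $W$. Divide time into rounds of $2r^2$ steps. Let $\widetilde P$ be the law under which, for $i=1,\dots,J$ in turn, the lifted walk performs $k$ rounds, each separately conditioned to end in $V_i$.

Each of these $k$ rounds starts within distance $2r$ of $x_i$. From any such point, the walk is in $V_i$ at any prescribed time in $[r^2,2r^2]$ with probability at least $c$. This has two consequences. First, $P_0\ge c^{kJ}\widetilde P$ on events depending on the $kJ$ rounds. Second, by \eqref{hit} and the strong Markov property, each of the $k$ conditioned rounds hits a given $S\in\cT_n(x)$, $x\in W\cap V_i$, with probability at least $c2^nr^{1-d}$, whatever the past.

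The $k$ rounds thus miss $S$ with conditional probability at most $e^{-c\beta2^n}$. There are at most $(3r)^de^{C2^n}\le e^{C'2^n}$ such sets $S$. For $\beta$ large, they are all hit with conditional probability at least $\frac12$. By \eqref{criterion},
\[
P_0[T_N\le2r^2kJ]\ge c^{kJ}2^{-J}.
\]
As $kJ\le CN^d/r$, this proves \eqref{goal}.

\smallskip
\emph{Case 2: $R\ge CN$.} Choose $r=4^n\in[N,4N)$. A round now starts at level $0$ of $E$, and ends at the first visit to level $0$ made after at least $r^2$ steps. Let $\tau$ be its duration. The vertical component is a lazy simple random walk, so $\tau>j$ has probability at most $Cr/\sqrt j$, for $j\ge1$. The same bound holds given the path up to any stopping time not exceeding $r^2$ at which the height is at most $r$ in absolute value.

Let $\widetilde P$ govern $k$ successive rounds, each conditioned on $\{\tau\le R^2\}$. This event has probability at least $1-Cr/R\ge\frac12$. So $P_0\ge e^{-Ckr/R}\widetilde P$ on events depending on the $k$ rounds, and a conditioned round has mean duration at most $CrR$. Lift the starting point of each round to $W$. By \eqref{hit} and the strong Markov property, a conditioned round hits the projection of a given $S\in\cT_n(x)$, $x\in W$, with probability at least $c2^nr^{1-d}$.

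For $\beta$ large, the union bound shows that the condition in \eqref{criterion} is met by the end of the $k$ rounds with $\widetilde P$-probability at least $\frac34$. By Markov's inequality, their total duration is at most $CkrR$ with $\widetilde P$-probability at least $\frac34$. As $kr\le CN^d$, we again obtain \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
Let $\Lambda\supseteq A$ be a finite connected subset of $\Gamma$, and collapse its complement to the point $\dagger$. Then \eqref{hyp} holds, and $B$ is the inner boundary of $\Lambda$. As $\Lambda\uparrow\Gamma$, the capacities $\capa_\Lambda$ of this network decrease to those of $\Gamma$. Under $\IP_h$, the field $h-\psi$ converges to $\varphi$ in finite-dimensional distributions.

Fix a finite $V\subset\Gamma$. The event that all clusters of $\{h-\psi>h\}$ meeting $A$ lie in $V$ depends on finitely many signs, and implies $\cD$ as soon as $B\cap V=\emptyset$. We apply Theorem \ref{field}, let $\Lambda\uparrow\Gamma$, and then let $V\uparrow\Gamma$. This proves the claim on $\varphi$.

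Next let $I^u$ be the union of the ranges in a Poisson process of walks with intensity $u\sum_x\kappa_xQ_x$. It avoids a set $S$ with probability $e^{-u\capa_\Lambda(S)}$. By inclusion--exclusion, its complement converges locally in law to $\cV^u$. The same limiting argument therefore applies once we know that
\begin{equation}\label{lupu}
P[I^{h^2/2}\text{ separates}]\le\IP_h[\cD].
\end{equation}
This follows from the coupling of \cite{Lu}, but we can also read it off Section 2. By \eqref{deriv} and \eqref{comp},
\[
\partial_s\Phi_s(U)\ge s\sum_x\kappa_x\big(E^Q_x[\Phi_s(U\cup\cR)]-\Phi_s(U)\big).
\]
The sum is the generator of the finite Markov chain $u\mapsto I^u$, applied to $\Phi_s$. So $s\mapsto E[\Phi_s(I^{(h^2-s^2)/2})]$ is non-decreasing on $[0,h]$. Comparing $s=0$ with $s=h$ gives \eqref{lupu}.
\end{proof}

\begin{remark}
1) The constants in Theorem \ref{main} have to depend on the degree. When $G$ is the complete graph on $n$ vertices, the walk covers its starting level during $O(\log n)$ visits to that level, so $T_G=n^{1+o(1)}$ in probability. The explicit constants show that $T_G\ge|G|^{2-o(1)}$ still holds when $\Delta=|G|^{o(1)}$.

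2) Two questions are not settled here. We do not know whether $T_G/|G|^2$ is tight over all bases of bounded degree; the upper half of Benjamini's conjecture is still the bound \eqref{upper}, with its logarithmic factor. Nor do we identify the constant in \eqref{twosided}. The limit law of \cite{LLW} suggests that $\log P_0[T_N\le t]$ is equivalent to $-u_*^2N^{2d}/(2(d+1)t)$ when $N^d\ll t\ll N^{2d}$, with $u_*$ the critical level on $\IZ^{d+1}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} A. Ab\"acherli and A.-S. Sznitman, Level-set percolation for the Gaussian free field on a transient tree, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018), 173--201.

\bibitem{BLM} J. Bricmont, J. L. Lebowitz and C. Maes, Percolation in strongly correlated systems: the massless Gaussian field, \emph{J. Stat. Phys.} 48 (1987), 1249--1268.

\bibitem{CLN} A. Chiarini, Z. Liu and M. Nitzschner, Phase transition for strongly correlated percolation models on supercritical Bernoulli clusters, arXiv:2609.08882.

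\bibitem{DS06} A. Dembo and A.-S. Sznitman, On the disconnection of a discrete cylinder by a random walk, \emph{Probab. Theory Related Fields} 136 (2006), 321--340.

\bibitem{DS08} A. Dembo and A.-S. Sznitman, A lower bound on the disconnection time of a discrete cylinder, arXiv:math/0701414.

\bibitem{DWW} J. Ding, M. Wirth and H. Wu, Crossing estimates from metric graph and discrete GFF, arXiv:2001.06447.

\bibitem{DPR18} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez, The sign clusters of the massless Gaussian free field percolate on $\IZ^d$, $d\ge3$ (and more), \emph{Comm. Math. Phys.} 362 (2018), 513--546.

\bibitem{DPR25} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez, Geometry of Gaussian free field sign clusters and random interlacements, arXiv:1811.05970.

\bibitem{DPR23} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez, Critical exponents for a percolation model on transient graphs, \emph{Invent. Math.} 232 (2023), 229--299.

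\bibitem{DGRST} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo and A. Teixeira, Phase transition for the vacant set of random walk and random interlacements, arXiv:2308.07919.

\bibitem{Ei} N. Eisenbaum, Une version sans conditionnement du th\'eor\`eme d'isomorphisme de Dynkin, \emph{S\'eminaire de Probabilit\'es XXIX}, Lecture Notes in Math. 1613 (1995), 266--289.

\bibitem{LLW} X. Li, Y. Liu and Y. Wang, Sharp asymptotics of disconnection time of large cylinders by simple and biased random walks, arXiv:2409.17900.

\bibitem{Lu} T. Lupu, From loop clusters and random interlacements to the free field, \emph{Ann. Probab.} 44 (2016), 2117--2146.

\bibitem{Ra} B. R\'ath, A short proof of the phase transition for the vacant set of random interlacements, \emph{Electron. Commun. Probab.} 20 (2015), no. 3.

\bibitem{SS} O. Schramm and S. Sheffield, Contour lines of the two-dimensional discrete Gaussian free field, \emph{Acta Math.} 202 (2009), 21--137.

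\bibitem{SiSz} V. Sidoravicius and A.-S. Sznitman, Percolation for the vacant set of random interlacements, \emph{Comm. Pure Appl. Math.} 62 (2009), 831--858.

\bibitem{Sz08} A.-S. Sznitman, How universal are asymptotics of disconnection times in discrete cylinders?, \emph{Ann. Probab.} 36 (2008), 1--53.

\bibitem{Sz09b} A.-S. Sznitman, On the domination of random walk on a discrete cylinder by random interlacements, \emph{Electron. J. Probab.} 14 (2009), 1670--1704.

\bibitem{Sz09a} A.-S. Sznitman, Upper bound on the disconnection time of discrete cylinders and random interlacements, \emph{Ann. Probab.} 37 (2009), 1715--1746.

\end{thebibliography}

\end{document}
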